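\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathbb M}
\newcommand{\vk}{\varkappa}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Ob}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\Ca}{\mathcal C}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{The Sobolev thresholds for real modified KdV on $\R$ and $\T$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact range of Sobolev spaces $H^s$ in which the real-valued modified Korteweg--de Vries equation is globally well-posed. On the line it is $s\ge-\frac12$ for both signs, so the scaling-critical space is included. On the circle, after the usual renormalization, it is $s\ge-\frac12$ in the defocussing case and $s\ge-\frac13$ in the focussing case. The proof compares commuting flows in a spatial coordinate that is transported by the solution. On the circle this determines the solution up to a translation, and the two thresholds come from the size of that translation.
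\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The initial value problem for the modified Korteweg--de Vries (mKdV) equation,
\begin{equation}\label{mkdv}
\p_tu+\p_x^3u=6\sigma u^2\p_xu,\qquad u(0)=u_0\in H^s(\M;\R),
\end{equation}
is called defocussing if $\sigma=1$ and focussing if $\sigma=-1$. Here $\M$ is $\R$ or $\T=\R/\Z$. Local solutions were constructed in \cite{KPV} for $s\ge\frac14$ on $\R$ and in \cite{B} for $s\ge\frac12$ on $\T$. Colliander, Keel, Staffilani, Takaoka and Tao \cite[Theorems 3 and 4]{CKSTT} showed that they are global, except in $H^{1/4}(\R)$, which was treated in \cite{Guo,Ki}. The KdV theorems of \cite{CKSTT} have since been extended to the optimal range $s\ge-1$ \cite{KT2,KV,Mo}. For mKdV the corresponding picture has been incomplete.

On the line, Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved global well-posedness for $s>-\frac12$. The scaling exponent $s=-\frac12$ was not reached, and in the defocussing case it was not known where well-posedness ends; see \cite{F,Ou}. On the circle, \eqref{mkdv} is globally well-posed for $s\ge0$ by Kappeler--Topalov \cite{KT1} and Forlano \cite{F}, and ill-posed for $s<0$ by Molinet \cite{Mo}. Below $L^2(\T)$ one has to remove an infinite transport speed and study
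\begin{equation}\label{ren}
\p_tu+\p_x^3u=6\sigma\big(u^2-\av{u^2}\big)\p_xu,\qquad \av f=\int_\T f\,dx .
\end{equation}
For $s\ge0$ this is \eqref{mkdv} in a moving frame \cite{B}. Kappeler and Molnar \cite{KM} treated \eqref{ren} in the Fourier--Lebesgue spaces $\mathcal FL^p$, $2<p<\infty$, locally in time in the defocussing case and globally for small data. We know of no well-posedness result for \eqref{ren} in a Sobolev space of negative index.

This paper finds the exact range of $s$ for both signs and both geometries. We put $\av f=0$ on $\R$, so that \eqref{ren} covers all cases, and write $S_t$ for its flow on $H^\infty=\bigcap_lH^l$. As in \cite{KT1,KV,HKV}, \emph{globally well-posed in $H^s$} means that for every $T$ the map $u_0\mapsto S_\cdot u_0$ extends continuously from $H^\infty$ to a map $H^s\to C([-T,T];H^s)$.

\subsection{GWP by commuting flows}

A priori bounds for $s>-\frac12$ are due to Killip--Vi\c san--Zhang \cite{KVZ} and, on the line, also to Koch--Tataru \cite{KoT}. The difficulty is therefore continuity in the data. The method of Killip and Vi\c san \cite{KV}, which we follow, approximates $S_t$ by Lipschitz flows that commute with it. One must then show that the difference of the two vector fields is small when tested against enough observables. For mKdV this difference contains $u^2$, which is not defined at a fixed time when $s<0$. In \cite{HKV} it is controlled by local smoothing, a tool that is not available on $\T$.

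\subsection{The phase $\theta$ and its drift}

We avoid $u^2$ by changing the spatial variable. Let $g$ be the diagonal Green's function of $-\p^2+u'+u^2+\vk^2$, and let $\theta$ be a normalized primitive of $1/g$. This is the classical Liouville coordinate, which links KdV to the Harry Dym and Camassa--Holm hierarchies; see \cite{McK}. The singular part of the flow transports $\theta$. As a result, the time derivative of $\int G(\theta)g\,dx$ is a continuous function on $H^{-1/2}$ (Lemma \ref{evol}).

The constant of integration in $\theta$ evolves in time, and we call it the \emph{drift}. On $\R$ it is the same for all solutions. On $\T$ it depends on the solution and must be estimated. Heuristically, a wave packet of mass $M$ at frequency $N$ moves the low frequencies with a speed that differs from the one removed in \eqref{ren} by $O(M^2/N^2)$ if $\sigma=1$. If $\sigma=-1$ the packet can stay concentrated as a breather, and the discrepancy is $M^3/N^2$. Its squared $H^s$ norm is $MN^{2s}$, which suggests the thresholds $-\frac12$ and $-\frac13$. Both turn out to be correct.

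\begin{theorem}\label{T1}
For either sign, \eqref{mkdv} is globally well-posed in $H^s(\R)$ for $s\ge-\frac12$.
\end{theorem}

\begin{theorem}\label{T2}
The defocussing equation \eqref{ren} is globally well-posed in $H^s(\T)$ for $s\ge-\frac12$.
\end{theorem}

\begin{theorem}\label{T3}
The focussing equation \eqref{ren} is globally well-posed in $H^s(\T)$ for $s\ge-\frac13$.
\end{theorem}

\begin{theorem}\label{T4}
These ranges are optimal. In each case, for every $s$ below the stated threshold, there is a sequence of smooth data converging in $H^s$ whose solutions do not converge in $C([0,T];H^s)$ for any $T>0$.
\end{theorem}

The range $s\ge0$ is covered by the works cited above, so we assume $s<0$. In Theorem \ref{T1} the new case is $s=-\frac12$. The focussing case of Theorem \ref{T4} on $\R$ goes back to \cite{BPS}.

Theorem \ref{T1} is false for complex-valued data \cite{HKV}. For the real focussing equation, \cite[Proposition A.3]{HKV} gives a weaker form of norm inflation in $H^{-1/2}$, starting from a bounded sequence of data. This is compatible with Theorem \ref{T1}, because our bounds are uniform on precompact sets of data and not on bounded sets.

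\subsection{Outline}
Sections 2 and 3 introduce the variables and the commuting flows. Section 4 proves Theorem \ref{T1} and reduces the periodic problem to a bound on the drift. That bound is proved by potential theory in Section 5 for $\sigma=1$, and by a Morawetz identity and a Strichartz estimate in Section 6 for $\sigma=-1$. Section 7 proves Theorem \ref{T4}.

\subsection{Notation}
We write $\|\cdot\|_r$ for the $L^r$ norm in $x$, and $\|f\|_{H^s_\ka}=\|(\ka+|\xi|)^s\widehat f\|_2$ for $\ka\ge1$. This norm tends to zero as $\ka\to\infty$, uniformly on precompact subsets of $H^s$. \emph{Smooth} means $H^\infty$. Put $v=\sqrt\sigma\,u$, which solves \eqref{ren} with $\sigma=1$, and
\[
\e_\ka=\|u\|_{H^{-1/2}_\ka},\qquad w_\ka=(2\ka+\p)^{-1}v,\qquad A_\ka=\|w_\ka\|_2 .
\]
By Plancherel,
\begin{equation}\label{norms}
\ka A_\ka^2\lesssim\e_\ka^2,\qquad \|u\|_{H^s_\ka}^2\sim\int_\ka^\infty K^{2s+1}A_K^2\,dK\quad(-\tfrac12\le s<0).
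\end{equation}
The subscript $\ka$ is dropped when it is clear. For dyadic $N$, $P_N$ is a smooth Littlewood--Paley projection to $N/2\le|\xi|\le2N$.

\section{Riccati variables}

We use the inequality $\|f\|_r\lesssim\sqrt r\,\|f\|_2^{2/r}\|f\|_{H^{1/2}}^{1-2/r}$ for $2\le r<\infty$ \cite{Oz}. In both geometries it follows from Hausdorff--Young after splitting at the frequency $\|f\|_{H^{1/2}}^2/\|f\|_2^2$. Summing the exponential series gives
\begin{equation}\label{MT}
\big\||f|^je^{C|f|}\big\|_r\lesssim\|f\|_2^{2/r}\delta^{\,j-2/r}\qquad\text{if }\|f\|_{H^{1/2}}\lesssim\delta\le1,\ \ jr\ge2 .
\end{equation}
The following substitution is the one in the classical B\"acklund transformation for mKdV \cite{Wa}.

\begin{lemma}\label{ric}
There is $\delta>0$ such that, for $\ka\ge1$ and $u$ in $B_\ka=\{\e_\ka<\delta\}$, the equations
\begin{equation}\label{riccati}
v=\varphi'+\ka\sinh2\varphi,\qquad v=-\psi'+\ka\sinh2\psi
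\end{equation}
have unique solutions in a ball of radius $O(\delta)$ in $H^{1/2}_\ka$. They take values in $\sqrt\sigma\,\R$ and are Lipschitz in $u$. They depend smoothly on $(u,\ka)$, also as maps from $H^l$ to $H^{l+1}$, $l=0,1,\dots$. Moreover
\begin{equation}\label{lin}
\|\varphi-w\|_2\lesssim\delta^2A,\qquad\|\varphi-w\|_1\lesssim A^2,
\end{equation}
and the same holds for $\psi$ with $(2\ka-\p)^{-1}v$ in place of $w$.
\end{lemma}

\begin{proof}
The first equation is
\begin{equation}\label{fix}
\varphi=w-\ka(2\ka+\p)^{-1}(\sinh2\varphi-2\varphi).
\end{equation}
The operator $\ka(2\ka+\p)^{-1}$ is uniformly bounded on every $L^r$, and maps $L^2$ to $H^{1/2}_\ka$ with norm $O(\ka^{1/2})$. On the ball, $\|\varphi\|_2\lesssim\ka^{-1/2}\delta$. So \eqref{MT} and an $L^4L^4$ H\"older inequality show that the last term of \eqref{fix} is $O(\delta^3)$ in $H_\ka^{1/2}$, with Lipschitz constant $O(\delta^2)$. The contraction principle applies, and \eqref{MT} gives \eqref{lin}. Higher regularity follows from \eqref{riccati} by induction. The proof for $\psi$ is the same.
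\end{proof}

Let $p=\varphi+\psi$ and $m=\varphi-\psi$. Then \eqref{riccati} becomes
\[
p'=-2\ka\cosh p\sinh m,\qquad 2v=m'+2\ka\sinh p\cosh m .
\]
Although $m$ may be unbounded, $\|p'\|_2\lesssim\ka A$, so that
\begin{equation}\label{pinf}
\|p\|_\infty^2\lesssim\ka A^2\lesssim\e_\ka^2 .
\end{equation}
Define
\begin{gather*}
\rho^\pm=\ka e^{\mp m}\cosh p,\qquad g^\pm=\frac1{2\rho^\pm},\qquad X=\tanh p,\qquad q^\pm=v^2\pm v',\\
\rho=\tfrac12(\rho^++\rho^-),\qquad g^e=\tfrac12(g^++g^-),\qquad g^o=\tfrac12(g^+-g^-).
\end{gather*}
The function $\rho$ is real for both signs of $\sigma$. Differentiation gives
\begin{equation}\label{ids}
p'=\rho^+-\rho^-,\quad X'=-4\ka^2g^o,\quad (g^e)'=2vg^o,\quad (g^o)'=2vg^e-X .
\end{equation}
Let $u$ be smooth. The functions $\mu_+=v+\ka e^{-2\varphi}$ and $\mu_-=v-\ka e^{2\psi}$ satisfy
\begin{equation}\label{mu}
\mu_\pm'+\mu_\pm^2=q^++\ka^2,\qquad\mu_+-\mu_-=2\rho^+,\qquad\mu_++\mu_-=(g^+)'/g^+ .
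\end{equation}
From this and the symmetry $v\mapsto-v$ we get, for $(g,q)=(g^\pm,q^\pm)$,
\begin{equation}\label{green}
2gg''-(g')^2-4(q+\ka^2)g^2=-1,\qquad \mathcal L_\ka g=0,
\end{equation}
where $\mathcal L_\ka=-\frac12\p^3+2(q+\ka^2)\p+q'$ is antisymmetric.

By \eqref{MT} and \eqref{lin},
\begin{equation}\label{alpha}
\alpha_\ka:=\sigma\int\Big(\frac\rho\ka-1\Big)dx=\sigma\int(\sinh^2\varphi+\sinh^2\psi)\,dx\sim A_\ka^2 .
\end{equation}
We set $k=\ka$ on $\R$, and $k=\av\rho=\av{\rho^\pm}=\ka(1+\sigma\alpha_\ka)$ on $\T$. The next lemma is the argument of \cite{KVZ}, which \eqref{alpha} makes available at the endpoint.

\begin{lemma}\label{apriori}
There is $\delta_0>0$ with the following property. Let $u(t)$ be a continuous path of smooth functions with $\e_{\ka_0}(u(0))\le\delta_0$. Suppose that every $\alpha_\ka$, $\ka\ge\ka_0$, is constant while $u(t)\in B_{\ka_0}$. Then $\e_{\ka_0}(u(t))\le\delta/2$ for all $t$, and
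\[
A_\ka(u(t))\sim A_\ka(u(0)),\qquad\|u(t)\|_{H^s_\ka}\sim\|u(0)\|_{H^s_\ka}\qquad(\ka\ge\ka_0,\ -\tfrac12\le s<0).
\]
\end{lemma}

\begin{proof}
The two equivalences hold while $u(t)\in B_{\ka_0}$, by \eqref{alpha} and \eqref{norms}. The case $s=-\frac12$ closes a continuity argument.
\end{proof}

From now on $\e_{\ka_0}(u)\le\delta_0$, with $\delta_0$ as small as needed, and all spectral parameters are at least $\ka_0$.

\section{Commuting flows}

In this section, quantities without a subscript are taken at the parameter $\vk$.

\begin{lemma}\label{transport}
Let $u(t)\in B_\vk$ be smooth. Suppose that there are functions $b,c$, with $c$ and $b$ minus a constant smooth, such that
\begin{equation}\label{bc}
b'=2vc,\qquad v_t=(vb)'-\tfrac12c''+2\vk^2c .
\end{equation}
Then, with $\beta^\pm=b\pm c$,
\begin{equation}\label{law}
\rho^\pm_t=(\beta^\pm\rho^\pm)',\qquad p_t=\beta^+\rho^+-\beta^-\rho^- .
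\end{equation}
\end{lemma}

\begin{proof}
We claim that
\[
\varphi_t=b\varphi'+\vk c\cosh2\varphi-\tfrac12c',\qquad\psi_t=b\psi'+\vk c\cosh2\psi+\tfrac12c' .
\]
The injective operator $\p+2\vk\cosh2\varphi$ sends $\varphi_t$ to $v_t$. It sends the claimed expression to
\[
bv'+b'\varphi'+2\vk vc\sinh2\varphi+2\vk^2c-\tfrac12c'',
\]
which is $v_t$ by \eqref{bc} and \eqref{riccati}. The formula for $\psi$ follows on replacing $(\vk,\varphi)$ by $(-\vk,-\psi)$. Thus
\[
p_t=bp'+2c\rho,\qquad m_t=bm'+2\vk c\sinh p\sinh m-c'.
\]
The first of these is the second identity in \eqref{law}. Together they give
\[
(\log\rho^+)_t=b(\log\rho^+)'+c'+2\vk ce^{-m}\sinh p .
\]
Since $(\log\rho^+)'=-2v+2\vk e^{-m}\sinh p$, the last term is $c(\log\rho^+)'+b'$. This proves the law for $\rho^+$, and $\rho^-$ is symmetric.
\end{proof}

The hypothesis \eqref{bc} holds for \eqref{ren} with
\begin{equation}\label{b1}
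\beta^\pm=2q^\pm-4\vk^2-6\av{v^2}.
\end{equation}
By \eqref{ids} it also holds for the \emph{$\ka$-flow} $v_\tau=X_\ka'$, when $\ka\ne\vk$, with
\begin{equation}\label{b2}
\beta^\pm=\gamma g^\pm_\ka,\qquad\gamma=\frac{2\ka^2}{\ka^2-\vk^2}.
\end{equation}
Up to normalization, these are the regularizing flows of \cite{HKV,F}. Both kinds of flow conserve every $\alpha_\vk$, by \eqref{law} and, for $\vk=\ka$, by continuity. Hence Lemma \ref{apriori} applies to them and to their compositions. The field $X_\ka'=-2\ka\sinh m_\ka/\cosh p_\ka$ is Lipschitz from $B_\ka$ to $L^2$, and smooth from $H^l$ to $H^{l+1}$. So the $\ka$-flow $\Phi^\ka_\tau$ is global, preserves smoothness, and is Lipschitz in $H^{-1/2}$ for bounded $\tau$.

We now attach a real number $d$ to $u$ and define
\[
\theta=x+d+\p^{-1}\Big(\frac\rho k-1\Big),\qquad\theta^\pm=\theta\pm\frac p{2k}.
\]
Here $\p^{-1}$ is $\int_{-\infty}^x$ on $\R$, and the primitive with mean zero on $\T$. Then
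\begin{equation}\label{theta}
(\theta^\pm)'=\rho^\pm/k,\qquad|\theta-x-d|\lesssim A^2 .
\end{equation}
We extend each flow to pairs $(u,d)$ by
\begin{equation}\label{drift}
d_t=\lim_{|x|\to\infty}b\quad\text{on }\R,\qquad d_t=\frac1{2k}\av{\beta^+\rho^++\beta^-\rho^-}\quad\text{on }\T .
\end{equation}
By \eqref{law}, this choice gives
\begin{equation}\label{thetat}
\theta^\pm_t=\beta^\pm(\theta^\pm)' .
\end{equation}
The extended $\ka$-flow is again Lipschitz in $H^{-1/2}\times\R$.

\begin{proposition}\label{commute}
The flows $\Phi^\ka$ commute with each other on smooth functions. For $\ka\neq\vk$, the extended flows $\Phi^\ka$ and $S$ commute.
\end{proposition}

\begin{proof}
Lemma \ref{transport}, used at the parameter $\ka$, gives $\p_tX_\ka=bX_\ka'+4\ka^2cg_\ka^e$. Along the $N$-flow this reads
\[
\p_\tau X_\ka=\frac{2(N^2g_N^eX_\ka'-\ka^2g^e_\ka X_N')}{N^2-\ka^2},
\]
which is symmetric in $\ka$ and $N$. So these two vector fields commute.

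By \eqref{ids}, $X_\ka'''=-8\ka^2v'g_\ka^e+4(v^2+\ka^2)X_\ka'$. Hence along \eqref{ren},
\[
\p_tX_\ka=-X_\ka'''+6(v^2-\av{v^2})X_\ka' .
\]
Also $\p_\tau\av{v^2}=-4\ka^2\av{(g_\ka^e)'}=0$ along the $\ka$-flow. Thus $\p_t\p_\tau v=\p_\tau\p_tv$.

The flows then commute as well. Indeed, if $u(t)$ solves one of the equations, the amount by which $\Phi^\ka_\tau u(t)$ fails to solve it obeys a linear homogeneous ODE in $\tau$, and it vanishes at $\tau=0$.

It remains to consider $d$ on $\T$. Fix a sign $\pm$, and let $\beta_1,\beta_2$ be given by \eqref{b1}, \eqref{b2}. By \eqref{law},
\[
\p_\tau(\beta_1\rho^\pm)-\p_t(\beta_2\rho^\pm)=\rho^\pm\big(\p_\tau\beta_1-\p_t\beta_2+\beta_1\beta_2'-\beta_2\beta_1'\big).
\]
From \eqref{ids}, $\p_\tau\beta_1=-8\ka^2(g_\ka^\pm)'$. From \eqref{law} at the parameter $\ka$,
\[
\p_t\beta_2=\beta_1\beta_2'-\beta_2\beta_1'-8\ka^2(g^\pm_\ka)' .
\]
So the right side vanishes, and the equations \eqref{drift} are compatible.
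\end{proof}

\section{Global well-posedness on $\R$}

Fix $\Xi\ge1$. A \emph{test function} is a Schwartz function on $\R$, or a trigonometric polynomial on $\T$, with Fourier support in $[-\Xi,\Xi]$. We norm it by $\|G\|=\|G'\|_2$. Test functions are entire, and
\[
G^*(x)=\sup_{z\in\C,\ |z|\le1}\big(|G'|+|G''|+|G'''|\big)(x+z)
\]
satisfies $\|G^*\|_2+\|G^*\|_\infty\lesssim\|G\|$. Constants in this section may depend on $\Xi$. Our observables are
\[
\Ob_\vk(u,d;G)=\vk^3\int\big[G(\theta^+)g^+-G(\theta^-)g^-\big]dx .
\]

\subsection{Recovering the solution}

\begin{lemma}\label{recover}
The functional $\Ob_\vk(u,d;\cdot)$ depends continuously on $(u,d)\in B_\vk\times\R$ in the norm dual to $\|\cdot\|$, and
\[
\Big|\Ob_\vk(u,d;G)-\int G'(x+d)\,v\,dx\Big|\lesssim(\e_\vk^2+\vk^{-1})\|G\| .
\]
\end{lemma}

\begin{proof}
Write $g^\pm=g^e\pm g^o$ and integrate by parts using $X'=-4\vk^2g^o$. This gives
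\[
\Ob_\vk=\frac\vk{4k}\sum_\pm\int\rho^\pm G'(\theta^\pm)\tanh p\,dx+\frac{\vk^2}{2k}\int\frac{p\cosh m}{\cosh p}\int_{-1/2}^{1/2}G'\Big(\theta+\frac{zp}k\Big)dz\,dx .
\]
The coefficients of $G'$ depend continuously on $u$ in $L^2$. Its arguments, less $x$, depend continuously on $(u,d)$ in $L^\infty$. This proves continuity.

By \eqref{MT}, \eqref{pinf} and \eqref{theta}, each of the two terms equals $\frac\vk2\int G'(x+d)p\,dx$ up to $O(\vk A^2\|G\|)$. By \eqref{lin}, we may replace $p$ by $4\vk(4\vk^2-\p^2)^{-1}v$ with the same error. Finally, replacing $4\vk^2(4\vk^2-\p^2)^{-1}$ by $1$ costs $O(\vk^{-2}\|u\|_{H^{-1/2}}\|G\|)=O(\vk^{-1}\|G\|)$.
\end{proof}

\subsection{Evolution of the observables}

\begin{lemma}\label{evol}
Let $\widetilde G=4G'/k-G'''/k^3$ and $\lambda=-4(\ka^2-\vk^2)^2/\ka$. Along the extended flows $S_t$ and $\Phi^\ka_\tau$,
\begin{align}
\p_t\Ob_\vk&=\vk^3\sum_\pm\pm\int(\rho^\pm)^2\,\widetilde G(\theta^\pm)\,dx,\label{Ot}\\
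\lambda\,\p_\tau\Ob_\vk&=\vk^3\sum_\pm\pm\int2\ka g^\pm_\ka\,(\rho^\pm)^2\,\widetilde G(\theta^\pm)\,dx .\label{Otau}
\end{align}
\end{lemma}

\begin{proof}
Fix a sign and put $f=G(\theta^\pm)g^\pm$. By \eqref{law} and \eqref{thetat}, $f_t=\beta f'-\beta'f$. Hence $\p_t\int f=2\int\beta f'$.

Expand $\mathcal L_\vk f$ using $(\theta^\pm)'=1/(2kg^\pm)$. The terms in $G''$ cancel. By \eqref{green}, the coefficient of $G$ vanishes and that of $G'$ is $(\rho^\pm)^2/k$. The result is
\[
\mathcal L_\vk f=\tfrac14(\rho^\pm)^2\widetilde G(\theta^\pm).
\]
For \eqref{b1} we have $2\int\beta f'=4\int qf'=4\int\mathcal L_\vk f$, which gives \eqref{Ot}. For \eqref{b2}, we use $\mathcal L_\vk g_\ka=2(\vk^2-\ka^2)g_\ka'$ and antisymmetry to get
\[
\int g_\ka\mathcal L_\vk f=2(\vk^2-\ka^2)\int g_\ka f' .
\]
This gives \eqref{Otau}.
\end{proof}

\subsection{Convergence}

Let $u_j$ be smooth and Cauchy in $H^s$, where $-\frac12\le s<0$. To prove well-posedness we must show that $S_tu_j$ is Cauchy in $C([-T,T];H^s)$. By Lemma \ref{apriori}, the part of $S_tu_j$ with $|\xi|>\Xi$ tends to zero in $H^s$ as $\Xi\to\infty$, uniformly in $j$ and $t$. So only bounded frequencies need to be considered. Let $d_\vk(t,u)$ be the second component of $S_t(u,0)$.

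\begin{proposition}\label{conv}
As $\vk\to\infty$,
\[
\limsup_{j,l\to\infty}\ \sup_{|t|\le T,\ \|G\|\le1}\Big|\int G'\big(x+d_\vk(t,u_j)\big)S_tu_j-\int G'\big(x+d_\vk(t,u_l)\big)S_tu_l\Big|\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
Fix $\vk$ and differentiate $\Ob_\vk$ along the path $t'\mapsto S_{t'}\Phi^\ka_{\lambda(t-t')}(u_j,0)$. By Proposition \ref{commute}, the derivative is \eqref{Ot} minus \eqref{Otau}. We have
\[
\|2\ka g_\ka^\pm-1\|_2\lesssim A_\ka\lesssim\ka^{-1/2},\qquad\|(\rho^\pm)^2\widetilde G(\theta^\pm)\|_2\lesssim_\vk\|G\| .
\]
Therefore
\[
\big|\Ob_\vk(S_t(u_j,0);G)-\Ob_\vk(\Phi^\ka_{\lambda t}(u_j,0);G)\big|\lesssim_\vk T\ka^{-1/2}\|G\| .
\]
For fixed $\ka$, the second term converges as $j\to\infty$, uniformly in $t$ and $G$. This is because $\Phi^\ka$ is Lipschitz and $\Ob_\vk$ is continuous. Letting $\ka\to\infty$, we see that the first term is uniformly Cauchy. Now apply Lemma \ref{recover}, noting that $\sup_{j,t}\e_\vk(S_tu_j)\to0$ as $\vk\to\infty$.
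\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
On $\R$, $d_\vk(t,u)=-4\vk^2t$ for every $u$. The functions $G'$ are dense in the subspace of $L^2$ with frequencies in $[-\Xi,\Xi]$. So Proposition \ref{conv} says that the part of $S_tu_j$ with $|\xi|\le\Xi$ is Cauchy in $C([-T,T];L^2)$.
\end{proof}

On $\T$, define
\begin{equation}\label{D}
D_\ka(t,u)=d_\ka(t,u)+t\big(4\ka^2+8\ka(k-\ka)\big).
\end{equation}
The mean of $u$ is conserved, and $k$ is continuous on $B_\ka$. So Proposition \ref{conv}, with $G$ an exponential, shows that $S_tu_j$ is Cauchy provided that
\begin{equation}\label{goal}
\sup_j\sup_{|t|\le T}|D_\ka(t,u_j)|\to0\quad\text{along a sequence }\ka\to\infty .
\end{equation}

\section{The drift in the defocussing case}

Theorem \ref{T2} follows from \eqref{goal} and the next estimate.

\begin{proposition}\label{defoc}
If $\sigma=1$ and $u\in H^\infty(\T)$ has $\e_\ka\le\delta_0$, then $|D_\ka(t,u)|\lesssim(1+|t|)\e_\ka$.
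\end{proposition}

Let $q=u'+u^2$, and let $\Sigma\subset[0,\infty)$ be the spectrum of $-\p^2+q$ on $\R$. Both sides of the estimate are continuous in $u\in H^3$, so we may assume that $\av u\ne0$.

We may also assume that $q$ is \emph{finite-gap}, meaning that $\Sigma$ has finitely many gaps. Such potentials are dense in $H^2(\T)$ \cite[Chapter 3]{Ma}. The energy $0$ lies below $\Sigma$, and $u$ is the logarithmic derivative of a positive Floquet solution at that energy. This logarithmic derivative depends continuously on $q$. The rest of this section applies to every finite-gap $q=u'+u^2$, whether or not $\av u=0$.

\subsection{Spectral facts}

For a compactly supported function $f$ on $\R$, write
\[
\Ca f(z)=\frac1\pi\int\frac{f(\xi)\,d\xi}{\xi-z},\qquad\Lambda f=-(\Re\Ca f)'=\frac1\pi\,\mathrm{p.v.}\!\int\frac{f(\xi)-f(\eta)}{(\xi-\eta)^2}d\eta ,
\]
and
\[
\E(f_1,f_2)=\int f_1\Lambda f_2=\frac1{2\pi}\iint\frac{(f_1(\xi)-f_1(\eta))(f_2(\xi)-f_2(\eta))}{(\xi-\eta)^2}\,d\xi\,d\eta .
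\]
Evaluating $\Lambda f$ at a negative minimum gives the \emph{maximum principle}: if $\Lambda f\ge0$ on an open set and $f\ge0$ off it, then $f\ge0$.

Let $\Gamma=\{\xi\in\R:\xi^2\notin\Sigma\}$. We use two classical facts.

\smallskip
\noindent{\bf(F1)} \cite{MO,Ma}. The quasimomentum at energy $z^2$, $\Im z>0$, is $\K(z)=z+\Ca h(z)$. Here $h\ge0$ is even, continuous, and positive exactly on $\Gamma$. We have $\Re\K'\ge0$ in the half-plane, and $\Re\K$ is nondecreasing on $\R$. On each component of $\Gamma$, $\Re\K$ is constant. These constants are distinct elements of $\pi\Z$.

\smallskip
\noindent{\bf(F2)} \cite{BBEIM,GH}. Along the flow, let $f_\pm$ be the two branches of the Baker--Akhiezer function. They are the Floquet solutions of
\[
-f''+qf=Ef,\qquad f_t=\beta f'-\tfrac12\beta'f,\qquad\beta=2q+4E-6\av{u^2},
\]
equal to $1$ at $x=t=0$. At $x=0$ and fixed $t$, the ratio $f_+/f_-$ is meromorphic in $E\in\C\setminus\Sigma$, symmetric under conjugation, and of modulus $1$ on $\Sigma$. Counted with multiplicity, it has at most two zeros or poles in each bounded gap, and no others. As $E=z^2\to\infty$,
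\[
\log|f_+/f_-|=2t\Im\big(4z^3-6\av{u^2}z\big)+o(1).
\]

By \eqref{mu}, $\mu_\pm=f_\pm'/f_\pm$ at $E=-\ka^2$, and $\K(i\ka)=ik$. Put
\[
\chi=\frac1{\ka^2+\xi^2},\qquad r=\Re\Ca h=\Re\K-\xi,\qquad a_0=\int\chi h .
\]
Then $\Lambda h=1$ on $\Gamma$ and $\ka a_0=\pi(k-\ka)$. Letting $\ka\to\infty$ in \eqref{alpha} gives $\frac1\pi\int h=\frac12\av{u^2}$.

Let $\mathcal G$ be the Green's function of $\C\setminus\Sigma$. Add to $\log|f_+/f_-|$ the terms $\pm\mathcal G(\cdot,E_i)$ that cancel its singularities, and divide by $2t$. The result $U$ is harmonic in $\C\setminus\Sigma$ and vanishes on $\Sigma$. (The use of Green's functions here follows \cite{SY}.) With $h_3(\xi)=U(\xi^2)$,
\[
U(z^2)=\Im\big(4z^3-6\av{u^2}z+\Ca h_3(z)\big).
\]
By symmetry, the normal derivative of this function vanishes on $\Gamma$. So $\Lambda h_3=12\xi^2-6\av{u^2}$ there. Directly from the definition,
\[
\Lambda(\xi^2h)=\xi^2\Lambda h-2\xi r-\frac1\pi\int h .
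\]
Thus $\zeta=h_3-12\xi^2h$ is even, vanishes off $\Gamma$, and satisfies
\begin{equation}\label{zeta}
\Lambda\zeta=24\,\xi r\quad\text{on }\Gamma .
\end{equation}
The divergent quantity $\av{u^2}$ has cancelled. With $a_1=\int\chi\zeta$, we find
\begin{equation}\label{U}
U(-\ka^2)=-4\ka^3-12\ka^2(k-\ka)+\frac\ka\pi a_1 .
\end{equation}
Near an endpoint of $\Gamma$, reflection shows that $h$ and $\zeta$ are smooth multiples of the square root of the distance to it. For $h$ the factor is positive. This justifies the integrals below.

Finally, since $\chi(\xi)-\chi(\eta)=(\eta^2-\xi^2)\chi(\xi)\chi(\eta)$, every even $f$ satisfies
\begin{equation}\label{comm}
\Lambda(\chi f)=\chi\Big[\Lambda f+2\xi\chi\Re\Ca f+\frac{1-2\xi^2\chi}\pi\int\chi f\Big].
\end{equation}

\subsection{Pointwise bounds}

Write $\e=\e_\ka$ and $R=\ka+|\xi|$.

\begin{lemma}\label{point}
We have
\[
\int\frac hR\sim\e^2,\qquad h\lesssim\e R^{1/2},\qquad|r|\lesssim\e R,\qquad\int\chi r^2h\lesssim\e^4 .
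\]
In particular $a_0\lesssim\e^2/\ka$.
\end{lemma}

\begin{proof}
For the first claim, integrate $\alpha_K=\frac1\pi\int h/(K^2+\xi^2)\,d\xi$ over $K\ge\ka$, and use \eqref{alpha} and \eqref{norms}. Since $\Re\K'\ge0$, for every $y>0$,
\begin{equation}\label{poisson}
h(\xi)\le\Im\K(\xi+iy)=y+\frac1\pi\int\frac{y\,h(\eta)\,d\eta}{(\xi-\eta)^2+y^2}.
\end{equation}
For $y\le R$ the right side is $\lesssim y+\e^2R/y$. Take $y=\e R^{1/2}$.

Apply Poisson's formula at $i\ka$ to $(\Ca h)^2$ and $(\Ca h)^3$. Since $\Ca h(i\ka)=i(k-\ka)$ with $k\ge\ka$,
\[
\int\chi r^2\le\int\chi h^2\lesssim\e^3,\qquad3\int\chi r^2h\le\int\chi h^3\lesssim\e^4 .
\]
Suppose that $|r(\xi)|\ge cR$ with $c\le1$. As $r'\ge-1$, we have $|r|\ge cR/2$ on an adjacent interval of length $cR/2$. Hence $c^3\lesssim\e^3$.
\end{proof}

\begin{lemma}\label{avg}
$\displaystyle D_\ka(t,u)=\frac{t\ka}{\pi k}\,a_1+\frac{8t\ka}k(k-\ka)^2+O(\e\ka^{-1/2})$.
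\end{lemma}

\begin{proof}
Let $\mathfrak g(\xi)=\mathcal G(\xi^2,-\ka^2)$. Then
\[
\mathcal G(z^2,-\ka^2)=\log\Big|\frac{z+i\ka}{z-i\ka}\Big|+\Im\Ca\mathfrak g(z),
\]
so $\Lambda\mathfrak g=2\ka\chi$ on $\Gamma$. By \eqref{comm} and Lemma \ref{point}, $\Lambda(\chi h)\ge\chi/2$ on $\Gamma$. The maximum principle gives $\mathfrak g\le4\ka\chi h$.

On the component where $\Re\K=\pi n>0$, the bound on $r$ gives $R\sim\ka+n$. So the terms $\mathcal G(-\ka^2,E_i)$ add up to at most
\[
C\e\ka\sum_{n\ge1}(\ka+n)^{-3/2}\lesssim\e\ka^{1/2}.
\]
At $E=-\ka^2$, \eqref{mu} and \eqref{thetat} give $\p_t\log(f_+/f_-)=2k\theta^+_t$. By \eqref{theta} and \eqref{pinf},
\[
\log(f_+/f_-)=2k\,d_\ka(t,u)+O(\e)\quad\text{at }x=0 .
\]
Hence $d_\ka=tU(-\ka^2)/k+O(\e\ka^{-1/2})$. Insert \eqref{U} and \eqref{D}.
\end{proof}

\subsection{An energy estimate}

\begin{lemma}\label{energy}
Let $\E_0=\E(\chi\zeta,\chi\zeta)$ and $a_2=\ka^2\int\chi^2\zeta$. Then
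\[
|a_1|+\E_0\lesssim\e^4,\qquad|a_2|\lesssim\ka^{1/2},\qquad a_1\le-\tfrac1{12}\E_0+O(\ka^{-1/2}).
\]
\end{lemma}

\begin{proof}
Let $F=\chi\zeta$. We use the ground state inequality (compare \cite{FS})
\[
(F(\xi)-F(\eta))^2\ge(h(\xi)-h(\eta))\Big(\frac{F^2}h(\xi)-\frac{F^2}h(\eta)\Big),
\]
where $F^2/h=0$ off $\Gamma$. It gives $\E_0\ge\E(F^2/h,h)=\int F^2/h$. Hence, for any $f$,
\begin{equation}\label{hardy}
\Big|\int f\chi\zeta\Big|\le\E_0^{1/2}\Big(\int f^2h\Big)^{1/2}.
\end{equation}
Put $Y=\int\xi\chi^2r\zeta$. By \eqref{hardy} and Lemma \ref{point},
\begin{equation}\label{Y}
|Y|\lesssim\e^2\E_0^{1/2},\qquad|a_2|\lesssim\e\ka^{1/2}\E_0^{1/2}.
\end{equation}

We now test \eqref{zeta} against two functions. The first is $\chi^2\zeta$. Since $\zeta$ is even,
\begin{align}
\E_0&=\E(\chi^2\zeta,\zeta)+\frac1{2\pi}\iint(\xi+\eta)^2(\chi^2\zeta)(\xi)\,(\chi^2\zeta)(\eta)\,d\xi\,d\eta\notag\\
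&=24Y+\frac{(a_1-a_2)a_2}{\pi\ka^2}.\label{e1}
\end{align}
The last term is at most $a_1^2/(4\pi\ka^2)$. So $\E_0^{1/2}\lesssim\e^2+|a_1|$.

The second is $\chi h$. The divided difference of $\xi\chi$ is $(\ka^2-\xi\eta)\chi(\xi)\chi(\eta)$, so symmetrization gives $\int\xi\chi rh=-\ka^2a_0^2/(2\pi)$. Computing $\E(\chi h,\zeta)$ once by \eqref{zeta} and once by \eqref{comm}, we get
\begin{equation}\label{e2}
-\frac{12}\pi\ka^2a_0^2=a_1+2Y+\frac{a_0}\pi(2a_2-a_1).
\end{equation}
With \eqref{Y}, this yields $|a_1|\lesssim\e^4+\e^2|a_1|$. The first two claims follow. For the third, eliminate $Y$ between \eqref{e1} and \eqref{e2}.
\end{proof}

Since $k-\ka\lesssim\e^2$, Lemmas \ref{avg} and \ref{energy} prove Proposition \ref{defoc}, and with it Theorem \ref{T2}.

\section{The drift in the focussing case}

Here $\sigma=-1$, and the data lie in a bounded subset of $H^{s}(\T)$ for some $s>-\frac12$. By Lemma \ref{apriori}, $\|w_\ka\|_\infty\lesssim\ka^{-s-1/2}$ along all the flows. We take $\ka_0$ dyadic and so large that this is small. Then \eqref{MT} and \eqref{fix} give $\|\varphi-w\|_\infty\lesssim\ka^{1/2}A\lesssim\ka^{-s-1/2}$, and so
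\begin{equation}\label{Lr}
\|\varphi-w\|_r\lesssim\|w\|_\infty^2\|w\|_r\qquad(1\le r\le\infty),
\end{equation}
with the analogous bound for $\psi$. The norms $\|(2K\pm\p)^{-1}v\|_r$, $\ka\le K\le2\ka$, are all comparable.

\subsection{A Morawetz identity}

The next lemma uses an interaction functional in the spirit of \cite{CKSTT2,PV}.

\begin{lemma}\label{mor}
For $\ka<K$,
\[
D_\ka(t,u)-D_K(t,u)=\int_0^t\!\int_\ka^KR_{K'}(S_{t'}u)\,dK'dt'+O(\ka^{-1}),
\]
where
\begin{equation}\label{R}
R_\ka=4\ka\av{m^4+3p^2m^2}+O\big(\ka\|w\|_\infty^2\|w\|_4^4+\ka A^4\big).
\end{equation}
For fixed smooth $u$ and fixed $t$, $D_K(t,u)\to0$ as $K\to\infty$.
\end{lemma}

\begin{proof}
Fix a sign and let $n_\ka=\rho_\ka^\pm/k$ and $V_\ka=\av{\beta^\pm_\ka n_\ka}$, with $\beta^\pm$ from \eqref{b1}. Since $\av{n_\ka}=1$ and $\beta_\ka^\pm-\beta_K^\pm=4(K^2-\ka^2)$, \eqref{law} gives
\[
\p_t\av{n_K\,\p^{-1}(n_\ka-1)}=4(K^2-\ka^2)\av{n_Kn_\ka}+V_K-V_\ka .
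\]
Differentiate in $K$ at $K=\ka$, and average over the two signs. The average of $V_\ka$ is $\p_td_\ka$. We obtain $\p_\ka\p_tD_\ka=\p_tI_\ka-R_\ka$, where $I_\ka$ is the average of $\av{\p_\ka n_\ka\,\p^{-1}(n_\ka-1)}$ and
\[
R_\ka=8\ka\Big(\frac{\ka^2}{k^2}\av{\cosh^2p\cosh2m}-1\Big)-8(k+\ka\,\p_\ka k-2\ka).
\]
From $(\p+2\ka\cosh2\varphi)\p_\ka\varphi=-\sinh2\varphi$ we get $\|\p_\ka\varphi\|_2\lesssim A/\ka$, and likewise for $\psi$. So $|I_\ka|\lesssim A^2/\ka\lesssim\ka^{-2}$, which accounts for the error $O(\ka^{-1})$.

Differentiating \eqref{mu} in $\ka$ gives $(g^+\p_\ka\mu_+)'=2\ka g^+-\p_\ka\mu_+$. As $k=\av{\mu_+}$ and $\av{g^o}=0$, it follows that $\p_\ka k=\av{\cosh m/\cosh p}$. Also $k/\ka=\av{\cosh p\cosh m}=1+O(A^2)$. Therefore
\[
R_\ka=8\ka\Big\langle\cosh^2p\cosh2m-3\cosh p\cosh m-\frac{\cosh m}{\cosh p}+3\Big\rangle+O(\ka A^4).
\]
The integrand is $\frac12m^4+\frac32p^2m^2+O(|p|^6+|m|^6)$. This proves \eqref{R}.

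For smooth $u$, as $K\to\infty$ we have $n_K\to1$ and $8K(k-K)\to4\av{v^2}$, locally uniformly in time. Hence $\p_tD_K\to(2-6+4)\av{v^2}=0$.
\end{proof}

In particular $|R_\ka|\lesssim\ka\|w_\ka\|_4^4$. A fixed-time Sobolev bound on this quantity only handles $s\ge-\frac14$. To do better, we average over the commuting flows, where dispersion is easy to use.

\subsection{A Strichartz estimate}

\begin{lemma}\label{str}
For dyadic $N\ge\ka_0$ and every $\eta>0$, along the $N$-flow,
\[
\frac1N\int_0^NN^{-2}\|P_Nu\|_4^4\,d\tau\le\frac\eta N\int_0^NN^2\|w_N\|_4^4\,d\tau+C_\eta\big(N^{5/2}A_N^4+N^4A_N^6\big),
\]
where $A_N$ is evaluated at $\tau=0$.
\end{lemma}

\begin{proof}
By \eqref{fix}, $f=P_Nv/N$ solves
\[
f_\tau=i\omega(D/N)f+\mathcal N,\qquad\omega(\xi)=\frac{4\xi}{4+\xi^2},\qquad\|\mathcal N\|_{4/3}\lesssim\|w_N\|_4^3 ,
\]
and $\|f\|_2\lesssim A_N$. We have $\omega''\ne0$ on $\frac13\le|\xi|\le3$. So on $\R$ the frequency-localized propagator has a kernel of size $O(N|\tau|^{-1/2})$, which decays rapidly for $N|x|\gg1+|\tau|$. For $|\tau|\le N$ its periodization obeys the same bound. Its norm from $L^{4/3}$ to $L^4$ is then $O(N^{1/2}|\tau|^{-1/4})$.

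By Young's inequality and $TT^*$, for each interval $J\subset[0,N]$,
\[
\|f\|_{L^4(J\times\T)}\lesssim N^{1/4}|J|^{1/8}A_N+N^{1/2}|J|^{1/4}\|w_N\|_{L^4(J\times\T)}^3 .
\]
Partition $[0,N]$ into $\nu$ intervals on which $N^{1/2}|J|^{1/4}\|w_N\|^2_{L^4(J\times\T)}=\eta_1$, allowing $\le$ on the last one. Let $W=N^{-1}\int_0^N\|w_N\|_4^4\,d\tau$. By H\"older's inequality,
\[
(\nu-1)\Big(\frac{\eta_1^2}N\Big)^{2/3}\le\sum_J|J|^{1/3}\|w_N\|_{L^4(J\times\T)}^{8/3}\le NW^{2/3}.
\]
Also $\sum_J|J|^{1/2}\le(\nu N)^{1/2}$. Summing fourth powers gives
\[
\frac1N\int_0^N\|f\|_4^4\,d\tau\lesssim\eta_1^4W+A_N^4\big(N^{1/2}+\eta_1^{-2/3}N^{4/3}W^{1/3}\big).
\]
Apply Young's inequality to the last term, multiply by $N^2$, and take $\eta_1$ small.
\end{proof}

\subsection{Averaging}

Let $\Phi_\tau$ be the composition of the flows $\Phi^N_{\tau_N}$ over dyadic $N\in[\ka_0,N_1]$, where $0\le\tau_N\le N$.

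\begin{lemma}\label{shift}
If $\ka\in3\cdot2^{\Z}$, then $|D_\ka(t,\Phi_\tau u)-D_\ka(t,u)|\lesssim\ka^{-1}$, uniformly in $t$, $\tau$ and $N_1$.
\end{lemma}

\begin{proof}
By Proposition \ref{commute}, applying $\Phi^N_{\tau_N}$ changes $d_\ka(t,u)$ by the difference of two drifts of the $N$-flow, one starting at $S_tu$ and one at $u$. It does not change $k$. By \eqref{b2} and \eqref{drift}, the speed of such a drift is
\[
\frac\gamma2\sum_\pm\av{g_N^\pm\rho_\ka^\pm/k}=\frac\gamma{2N}\big(1+O(A_N^2+A_NA_\ka)\big),\qquad|\gamma|\lesssim\min(1,N^2/\ka^2).
\]
The main terms cancel in the difference. The total change is therefore at most
\[
C\sum_N\min(1,N^2/\ka^2)\big(N^{-1}+(N\ka)^{-1/2}\big)\lesssim\ka^{-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We verify \eqref{goal} for smooth $u$ in a precompact subset of $H^{-1/3}$. Constants may depend on this set. Let $\ka<K$ lie in $3\cdot2^\Z$, with $\ka\geq2\ka_0$. Let $\mathbb E$ denote the average of a function of $\Phi_\tau S_{t'}u$, over $t'$ between $0$ and $t$ and over all $\tau_N\in[0,N]$. For dyadic $N\ge\ka_0$, put
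\[
x_N=N^2\,\mathbb E\|w_N\|_4^4,\qquad y_N=N^{-2}\,\mathbb E\|P_Nu\|_4^4,\qquad e_N=N^{4/3}A_N(u)^2 .
\]
Let $\varpi_N=\min\{N/\ka,1,K/N\}^{1/2}$. By Lemmas \ref{mor} and \ref{shift},
\begin{equation}\label{Dx}
|D_\ka(t,u)-D_K(t,u)|\lesssim|t|\sum_N\varpi_Nx_N+\ka^{-1}.
\end{equation}
Since $\|P_Lw_N\|_4\lesssim\|P_Lu\|_4/\max(N,L)$, H\"older's inequality gives
\begin{equation}\label{xy}
x_N\lesssim N^{-2}+\sum_{L\ge\ka_0}\min\Big(\frac NL,\frac LN\Big)y_L .
\end{equation}
Bernstein's inequality gives $y_N\lesssim N^{1/3}$, so the sum in \eqref{Dx} is finite. For $N\le N_1$ the flows commute, and we may integrate in $\tau_N$ first. Lemma \ref{str} then gives
\[
y_N\le\eta x_N+C_\eta(N^{-1/6}e_N^2+e_N^3)\le\eta x_N+C_\eta'e_N .
\]
Multiply \eqref{xy} by $\varpi_N$ and sum. For small $\eta$ the terms $\eta x_N$ are absorbed, leaving
\[
\sum_N\varpi_Nx_N\lesssim\ka^{-1/2}+\sum_N\varpi_Ne_N+\sum_{N>N_1}(K/N)^{1/2}N^{1/3}.
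\]
In \eqref{Dx}, let $N_1\to\infty$ and then $K\to\infty$. We get
\[
|D_\ka(t,u)|\lesssim(1+|t|)\Big(\ka^{-1/2}+\sum_N\min(N/\ka,1)^{1/2}e_N\Big).
\]
By \eqref{norms}, $\sum_{N\ge L}e_N\sim\|u\|^2_{H^{-1/3}_L}$. So the right side tends to zero uniformly as $\ka\to\infty$.
\end{proof}

\section{Ill-posedness below the thresholds}

We prove Theorem \ref{T4}. It is enough to find two sequences of data with the same limit whose solutions cannot have the same limit, since the two can be interlaced.

\subsection{The line}

Let $s<-\frac12$. If $\sigma=-1$, the solitons $N\operatorname{sech}(N(x-N^2t))$ converge in $H^s$ to $\pi$ times the Dirac mass at $t=0$. They converge weakly to $0$ for each $t>0$, so they do not converge in $C([0,T];H^s)$; compare \cite{BPS}.

Let $\sigma=1$. Take $\Psi\in C_c^\infty(-3,0)$ with $0\le\Psi\le1$ and $\Psi=1$ on $[-2,-1]$. Set
\[
\Psi_\ell(x)=\log(1/\ell)\,\Psi(x/\ell),\qquad u_\ell=\Psi_\ell' .
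\]
Then $u_\ell\to0$ in $H^s$ as $\ell\to0$. Consider the solution of
\[
f_1'=-izf_1+u_\ell f_2,\qquad f_2'=u_\ell f_1+izf_2
\]
that equals $(e^{-izx},0)$ to the left of the support. The reflection coefficient is $\mathfrak r_\ell(z)=f_2(0)/f_1(0)$. Since $(|f_1|^2-|f_2|^2)'\ge0$ for $\Im z\ge0$, it is holomorphic and bounded by $1$ in the upper half-plane.

At $z=i$, write $f_2/f_1=\tanh(\Psi_\ell-Z)$. Then $Z'=\sinh(2\Psi_\ell-2Z)$ and $Z(-3\ell)=0$, so $Z\ge0$. On $[-2\ell,-\ell]$ we have $Z'\gtrsim\ell^{-2}$ as long as $Z\le2$, so $Z$ reaches $2$. Everywhere $Z'\ge-\sinh4$ when $Z\le2$, so $Z(0)\ge1$ for small $\ell$. Thus $|\mathfrak r_\ell(i)|\ge\tanh1$. By Montel's theorem, a subsequence of $\mathfrak r_\ell$ converges to some $\mathfrak r\not\equiv0$.

Fix $t>0$. The Marchenko equation \cite{AKNS} states that $S_tu_\ell(x)=2f(0)$, where $f$ solves
\[
f-\mathbf F^2f=F_\ell(2x+\cdot)\ \text{ on }[0,\infty),\qquad\mathbf Ff(y)=\int_0^\infty F_\ell(2x+y+y')f(y')\,dy',
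\]
and
\[
F_\ell(x)=\frac1{2\pi}\int_\R\mathfrak r_\ell(z)e^{8iz^3t+izx}dz .
\]
As in \cite{GR}, move the contour to $\Im z=1$, where $e^{8iz^3t}$ has Gaussian decay. It follows that $|F_\ell(x)|\lesssim_te^{-x}$, and that $F_\ell$ converges pointwise to an entire function $F\not\equiv0$.

For $x\ge x_0$, with $x_0$ large, the Neumann series for $f$ converges uniformly in $\ell$. So $S_tu_\ell$ converges boundedly on $[x_0,\infty)$ to a function $u_*$ with
\[
|u_*(x)-2F(2x)|\le\sup_{y\ge2x_0}|F(y)| .
\]
If $u_*$ vanished there, $F$ would vanish on a half-line, which is impossible. Hence $S_tu_\ell$ does not tend to $S_t0=0$, even as a distribution.

\subsection{The circle, focussing case}

Let $s<-\frac13$ and choose $\frac23<a<\min(1,-2s)$. Fix a smooth nonconstant $u_*$, and a real $Q\in C_c^\infty(-\frac12,\frac12)$ with $\int Q^4>4\int(Q')^2$. For large dyadic $N$, put $M=N^a$ and
\[
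u_N=u_*+MQ(Mx)\cos Nx\qquad(|x|\le\tfrac12).
\]
Then $u_N\to u_*$ in $H^s$, and $u_N$ is bounded in $H^{-a/2}$. So Section 6 applies.

We first show that the solution $u=S_tu_N$ stays concentrated. The following functional is of the type used for breathers in \cite{AM}:
\[
\mathcal F=\int(u''+N^2u)^2+2N^2u^4-10u^2(u')^2+2u^6 .
\]
It is a combination of the conserved quantities $\int u^2$, $\int(u')^2-u^4$ and $\int(u'')^2-10u^2(u')^2+2u^6$. Since $N^{2/3}\ll M\ll N$, at time zero
\[
\mathcal F=N^2M^3\Big(2\int(Q')^2-\frac12\int Q^4+o(1)\Big)\le-cN^2M^3 .
\]
The first two conservation laws give $\|u\|_2^2\lesssim M$ and $\|u'\|_2^2\lesssim N^2M$. So $\|u\|_\infty^2\lesssim NM$. Let $\Delta=\|u''+N^2u\|_2$. Then at all times
\begin{equation}\label{Delta}
\Delta^2+cN^2M^3\le5N^2\|u\|_4^4+5N^{-2}\|u'\|_4^4 .
\end{equation}
Write $u=u^{(1)}+u^{(2)}$ with $u^{(1)}=(P_{N/2}+P_N+P_{2N})u$. Then $N^2\|u^{(2)}\|_2+\|\p^2u^{(2)}\|_2\lesssim\Delta$. By $\|f'\|_4^4\lesssim\|f\|_\infty^2\|f''\|_2^2$, the contribution of $u^{(2)}$ to the right side of \eqref{Delta} is $O(M\Delta^2/N)$, which can be absorbed. Hence $\|u^{(1)}\|_4^4\gtrsim M^3$ for all $t$.

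Fix a large dyadic $\ka$ and let $\mathcal B=\sum_{L\ge\ka}L^{-2}\|P_Lu\|_4^4$. We have just shown that $\mathcal B\gtrsim M^3/N^2$, which tends to infinity. The linear part of $m_K$ is $m_K^{\rm lin}=-2\p(4K^2-\p^2)^{-1}v$. As in \eqref{xy},
\[
\int_\ka^\infty K\|m^{\rm lin}_K\|_4^4\,dK\gtrsim\mathcal B,\qquad\int_\ka^\infty K\|w_K\|_4^4\,dK\lesssim\mathcal B+C_\ka .
\]
Both $m^4$ and $p^2m^2$ are nonnegative, and $\|w_K\|_\infty$ is small. So \eqref{R} and \eqref{Lr} give $\int_\ka^\infty R_K\,dK\ge c\mathcal B-C_\ka$. By Lemma \ref{mor},
\begin{equation}\label{runaway}
d_\ka(t,u_N)\to\infty\qquad\text{for every }t>0 .
\end{equation}

Suppose that $S_tu_N$ converges in $C([0,T];H^s)$. By interpolation it converges in $C([0,T];H^{-1/2})$. By Lemma \ref{recover}, if $\ka$ is large there is $G=e^{2\pi ilx}$, $l\ne0$, with $\Ob_\ka(u_*,0;G)\ne0$. Note that
\begin{equation}\label{phase}
\Ob_\ka(u,d;G)=e^{2\pi ild}\,\Ob_\ka(u,0;G).
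\end{equation}
For $t$ in a small interval $[0,t_0]$ and large $N$, both $\Ob_\ka(S_tu_N,0;G)$ and $\Ob_\ka(S_t(u_N,0);G)$ are close to $\Ob_\ka(u_*,0;G)$. For the first this follows from the assumed convergence. For the second it follows because \eqref{Ot} is bounded. So $e^{2\pi ild_\ka(t,u_N)}$ stays near $1$ on $[0,t_0]$. As $d_\ka$ is continuous in $t$ and starts at $0$, this contradicts \eqref{runaway}.

\subsection{The circle, defocussing case}

Let $s<-\frac12$ and fix a small $\e_0>0$. By the theorem of Marchenko and Ostrovskii \cite{MO}, the maxima of $h$ over the gaps can be prescribed. So there is a $1$-periodic $q_n$ with $\inf\Sigma=0$ whose only open gaps are the first and the $n$th, with maxima $1$ and $\e_0\sqrt n$. Let $u_n$ be the logarithmic derivative of its periodic ground state. Then $q_n=u_n'+u_n^2$ and $\av{u_n}=0$. Denote the positive components of $\Gamma$ by $\Gamma_1$ and $\Gamma_n=(\xi_0-L,\xi_0+L)$.

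\smallskip
\noindent{\bf Step 1: the data.}
The function $(L^2-(\xi-\xi_0)^2)_+^{1/2}$ satisfies $\Lambda f=1$ on its support. By the maximum principle, the half-length of any component is at most the maximum of $h$ on it. Hence $\|r\|_2^2=\|h\|_2^2\lesssim n^{3/2}$. As $r'\ge-1$, we get $|r|\lesssim\sqrt n$, so $\xi_0=\pi n+O(\sqrt n)$. Off $\Gamma$ we have $(\Re\K)'=1-\Lambda h\ge1$, so $\Gamma_1\subset(0,\pi+2)$.

It follows that $\Lambda(h1_{\Gamma_n})=1+o(1)$ on $\Gamma_n$. The maximum principle now gives $L\sim\e_0\sqrt n$.

For large $n$, we therefore have $\int h/(\ka+|\xi|)\lesssim\ka^{-1}+\e_0^2$. The first equivalence in Lemma \ref{point} holds whenever $\e_\ka<\delta$, and $\e_\ka(u_n)\to0$ as $\ka\to\infty$. By continuity in $\ka$, $\e_\ka(u_n)\lesssim\e_0$ for all $\ka\ge\ka_0$, with $\ka_0$ independent of $n$. So a subsequence of $u_n$ converges in $H^s$ to some $u_*\in H^{-1/2}$ with mean zero.

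On $\{\e_\ka\le\delta/2\}$, the functions $\varphi,\psi$ are bounded in $H^{1/2}$ and $p$ is bounded in $H^1$. By Rellich's theorem, \eqref{MT} and uniqueness in Lemma \ref{ric}, the quantities $k$, $\Ob_\ka$ and the right side of \eqref{Ot} are continuous on this set in the $H^s$ topology.

In particular $u_*\ne0$. Otherwise $a_0\to0$, so $\int_{\Gamma_1}h\to0$, and \eqref{poisson} with $y=\frac12$ contradicts $\max_{\Gamma_1}h=1$.

\smallskip
\noindent{\bf Step 2: the drift.}
Let $F(\xi)=F_0((|\xi|-\xi_0)/L)$, where $F_0\in C_c^\infty(-1,1)$ is odd and $\int xF_0\,dx=-1$. Then $\E(F,F)+\|\Ca F\|_\infty\lesssim1$. By \eqref{zeta} and \eqref{comm},
\[
\E(\chi\zeta,F)=24\int\xi\chi rF-2\int\xi\chi^2\zeta\Re\Ca F-\frac{2a_2-a_1}\pi\int\chi F .
\]
Fix $\ka$ and let $n\to\infty$. Since $r=\pi n-\xi$ on $\Gamma_n$, the first term is $48L^2/(\pi n)+o(1)$. The second is $O(\ka^{-1/2})$, by \eqref{hardy} and Lemma \ref{energy}. The third is $o(1)$. By Cauchy--Schwarz,
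\[
\liminf_n\E_0^{1/2}\ge c\e_0^2-C\ka^{-1/2}.
\]
Also $\limsup_n(k-\ka)\lesssim\ka^{-1}$. Lemmas \ref{avg} and \ref{energy} now give, for $0<t\le1$,
\begin{equation}\label{lag}
\limsup_nD_\ka(t,u_n)\le-c\,\e_0^4\,t+C\ka^{-1/2}.
\end{equation}

\smallskip
\noindent{\bf Step 3: comparison.}
Take smooth $\tilde u_n\to u_*$ in $H^{-1/2}$. By Theorem \ref{T2}, $S_t\tilde u_n$ converges in $C([0,T];H^{-1/2})$ to some $u_*(t)$. Suppose that $S_tu_n$ has the same limit in $C([0,T];H^s)$.

Choose $G=e^{2\pi ilx}$, $l\neq0$, and $0<t_0\le\min(1,T)$ with $\int Gu_*(t)\ne0$ on $[0,t_0]$. By Lemma \ref{recover}, $\Ob_\ka(u_*(t),0;G)\ne0$ on $[0,t_0]$ for all large $\ka$. The quotient of \eqref{Ot} by $\Ob_\ka$ does not depend on $d$, and by Step 1 it has the same uniform limit along both sequences. By \eqref{phase}, so does $e^{2\pi ild_\ka}$, and hence so does $d_\ka$. The values of $k$ also have a common limit. Thus
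\[
D_\ka(t_0,u_n)-D_\ka(t_0,\tilde u_n)\to0 .
\]
By Proposition \ref{defoc}, $\sup_n|D_\ka(t_0,\tilde u_n)|\to0$ as $\ka\to\infty$. This contradicts \eqref{lag} and completes the proof of Theorem \ref{T4}. \qed

\end{document}
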